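# Travelling light: tours in 3-edge-connected cubic graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a 3-edge-connected cubic graph. Sebő's uniform cover conjecture, a special case of the four-thirds conjecture for the travelling salesman problem, states that the all-$\frac89$ vector on $E(G)$ is a convex combination of tours of $G$. Haddadan, Newman and Ravi obtained $\frac{18}{19}$ in place of $\frac89$, and Haddadan and Newman improved this to $\frac{17}{18}$. Here we prove the conjecture, for all 3-edge-connected graphs. Moreover, given non-negative edge weights, a tour carrying at most $\frac89$ of the total weight can be found in polynomial time. On the way we show that, in the cubic case, a 2-edge-connected spanning subgraph carrying at most $\frac45+\varepsilon$ of the total weight can also be found in polynomial time.

*Keywords:* tour, uniform cover, perfect matching, edge-cut, cubic graph.
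*MSC:* 05C70, 05C45, 90C27.

## 1 Introduction

A *tour* of a graph is a multiset of its edges forming a connected spanning subgraph in which all degrees are even. The four-thirds conjecture asserts that, for every point $x$ of the subtour polytope, the vector $\frac43x$ dominates a convex combination of tours. The all-$\frac23$ vector on the edges of a 3-edge-connected cubic graph is such a point. In 2014, Sebő, Benchetrit and Stehlík [13] singled out this case, which has become known as Sebő's conjecture.

**Conjecture 1.1** (Sebő, see [13, 8]). *Let $G$ be a 3-edge-connected cubic graph. Then the all-$\frac89$ vector on $E(G)$ is a convex combination of tours of $G$.*

Wolsey's analysis of Christofides' algorithm [15] gives the constant $1$. Haddadan, Newman and Ravi [8] lowered it to $\frac{18}{19}$. To our knowledge, the best general result so far is the following.

**Theorem 1.2** (Haddadan & Newman, 2023 [7]). *Let $G$ be a 3-edge-connected cubic graph. Then the all-$\frac{17}{18}$ vector on $E(G)$ dominates a convex combination of tours of $G$.*

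Boyd and Sebő [2] verified the conjecture for Hamiltonian graphs. It is also known that $G$ has a tour with at most $\frac89|E(G)|$ edges [3, 12], and this count has since been improved [14]. The conjecture, however, asks for such a tour under every weighting of the edges. We prove it, without any assumption on the degrees.

**Theorem 1.3.** *Let $G$ be a 3-edge-connected graph. Then the all-$\frac89$ vector on $E(G)$ is a convex combination of tours of $G$.*

We shall work with the following weighted and algorithmic form.

**Theorem 1.4.** *Let $G$ be a 3-edge-connected graph with a weighting $w$. Then $G$ has a tour of weight at most $\frac89w(E(G))$ which uses every edge at most twice. Such a tour can be found in polynomial time.*

To deduce Theorem 1.3, consider the finitely many tours using every edge at most twice. If the all-$\frac89$ vector dominated no convex combination of them, a separating hyperplane would give a weighting contradicting Theorem 1.4. So take a dominated combination, and let $e$ be an edge whose average multiplicity is below $\frac89$. Adding two copies of $e$ to every tour avoiding $e$ would raise this average to at least $1$. Doing so in a suitable share of these tours raises it to exactly $\frac89$.

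The proof of Theorem 1.4 has two steps. In the first, we delete a matching and keep the graph 2-edge-connected.

**Theorem 1.5.** *Fix a rational $\beta$ with $0<\beta<\frac15$. Given a 3-edge-connected cubic graph $G$ with a weighting $w$, one can find in polynomial time a set $D$ of edges such that $G-D$ is 2-edge-connected and $w(D)\ge\beta\, w(E(G))$.*

This step follows the induction by which Kardoš, Máčajová and Zerafa [9] find a perfect matching meeting prescribed circuits. They solve the two sides of a 3-edge-cut separately, prescribing a cut edge so that the solutions fit. When no small cut is left, they remove adjacent vertices and extend a solution of the smaller graph. We apply this scheme to a different kind of matching, and attach a price to each possible prescription.

Boyd and Legault [1] used the same two operations to prove that $D$ exists for $\beta=\frac15$, and Legault [10] reached $\beta=\frac29$. Their arguments do not give polynomial algorithms, and the efficient constructions we know of [6] give smaller values than ours. Either existence result would suffice for Theorem 1.3.

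In the second step, we take a random even subgraph of $G-D$ and connect it up with doubled edges. Its components are counted using a fact which also underlies the removable pairings of Mömke and Svensson [12]: a perfect matching never contains two edges at one vertex. The new point is to apply this count separately at each weight threshold, after contracting the lighter edges. The count is too weak at contracted vertices of degree four or five, and the matching $D$ is chosen to pay for these.

### 1.1 Important definitions and notation

Graphs are finite, have at least two vertices, and may have parallel edges but no loops. A *weighting* of $G$ is a map $w\colon E(G)\to\mathbb Q_{\ge0}$, and $w(A)$ is the total weight of a set or multiset $A$ of edges.

For $X\subseteq V(G)$, let $E(X)$ be the set of edges with both ends in $X$, and let $\delta(X)$ be the set of edges with exactly one end in $X$. We put $d(X)=|\delta(X)|$, and write $d_H(X)$ for the number of edges of $\delta(X)$ in a subgraph $H$. A *3-cut* is a set $\delta(X)$ with $d(X)=3$. It is *non-trivial* if both $X$ and its complement have at least two vertices.

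An *even subgraph* is a set of edges containing an even number of edges at every vertex. It therefore meets every $\delta(X)$ in an even number of edges. For $A\subseteq E(G)$, we denote by $c(A)$ the number of components of the graph $(V(G),A)$.

The *subtour polytope* consists of the non-negative vectors $x$ on the edges of a complete graph with at least three vertices such that $x(\delta(v))=2$ for every vertex $v$, and $x(\delta(X))\ge2$ for every non-empty proper vertex set $X$. These conditions imply that all coordinates are at most $1$.

## 2 Deletable sets

**Definition 2.1.** A set $D$ of edges of a cubic graph $G$ is *deletable* if the spanning subgraph $G-D$ is 2-edge-connected.

A deletable set is a matching, and all its subsets are deletable.

The following example shows why we delete edges at all. Take the prism over a circuit of odd length $k$, and give weight $0$ to the rungs and weight $1$ to the other $2k$ edges. By parity, a perfect matching contains both or neither of the two edges between consecutive rungs. If it contains $j$ such pairs, then the complementary 2-factor has weight $2k-2j$, and connecting it up with doubled edges costs at least $2(j-1)$. For $k\ge11$, no tour of this kind is light enough.

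We now describe the two operations of the induction.

**Lemma 2.2.** *Let $G$ be a 3-edge-connected cubic graph with at least four vertices and no non-trivial 3-cut, and let $f\in E(G)$. Let $G_f$ arise by deleting $f$ and suppressing its two ends. Then $G_f$ is a 3-edge-connected cubic graph. If $D$ is deletable in $G_f$ and contains neither of the two new edges, then $D\cup\{f\}$ is deletable in $G$.*

*Proof.* The graph $G$ is simple, since two parallel edges would give a cut of size two. Hence $G_f$ has no loops.

Let $f=uv$, and choose a neighbour $u'\ne v$ of $u$ and a neighbour $v'\ne u$ of $v$. Suppose that $G_f$ has a cut of size at most two. Put $u$ on the side of $u'$, and $v$ on the side of $v'$. The resulting cut of $G$ has at most two edges other than $f$, so it is a 3-cut containing $f$. One side contains $u,u'$ and the other contains $v,v'$. The cut is thus non-trivial, a contradiction.

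The last assertion holds because $G-(D\cup\{f\})$ is a subdivision of $G_f-D$. ∎

**Lemma 2.3.** *Let $\delta(X)$ be a 3-cut of a 3-edge-connected cubic graph $G$. Let $G_1$ and $G_2$ arise by contracting $V(G)\setminus X$ and $X$, respectively, to a vertex. Suppose that $D_1$ and $D_2$ are deletable in $G_1$ and $G_2$, and contain the same edges of $\delta(X)$. Then $D_1\cup D_2$ is deletable in $G$.*

*Proof.* Put $H=G-(D_1\cup D_2)$. Every component of $H[X]$ sends at least two edges to the contracted vertex of $G_1-D_1$, which has degree at most three. So $H[X]$ is connected, and likewise $H-X$ is connected. It follows that $H$ is connected.

Every edge of $H$ lies on a circuit of $G_1-D_1$ or of $G_2-D_2$. If this circuit passes through the contracted vertex, we can complete it by a path in the connected side which that vertex represents. Hence $H$ has no bridge. ∎

*Proof of Theorem 1.5.* The algorithm is recursive. Let $n=|V(G)|$. If $n=2$, we return a heaviest of the three edges.

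For a graph $G'$ as in Lemma 2.2, a weighting $w'$ and an edge $f$, *reducing at $f$* means the following. We give weight $0$ to the two new edges of $G'_f$, and call the algorithm on $G'_f$. We then discard the new edges from its output and add $f$. The result is a deletable set $D$ of $G'$ with $f\in D$ and
$$w'(D)\ge w'(f)+\beta\bigl(w'(E(G'))-w'(f)-w'(N(f))\bigr),\tag{1}$$
where $N(f)$ consists of the four edges adjacent to $f$. If $f$ is a heaviest edge, this gives
$$w'(D)\ge\beta\,w'(E(G'))+(1-5\beta)\,w'(f).\tag{2}$$

**Case A.** *The graph $G$ has no non-trivial 3-cut.* We reduce at a heaviest edge, and are done by (2).

**Case B.** *The graph $G$ has a non-trivial 3-cut.* Choose such a cut $\delta(X)=\{e_1,e_2,e_3\}$ with $|X|$ minimum, so that $3\le|X|\le n/2$. Let $G_1,G_2$ be as in Lemma 2.3. Both are 3-edge-connected and cubic, and $G_1$ has no non-trivial 3-cut by the choice of $X$. Put $W=w(E(X))$, and let $m$ be the largest weight in $E(X)$.

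We first prepare an answer inside $X$ for each possible prescription on the cut. We maintain sets $D_0,D_1,D_2,D_3\subseteq E(X)$, with weights $g_i=w(D_i)$, such that:

- $D_0$ is deletable in $G_1$;
- $D_i\cup\{e_i\}$ is deletable in $G_1$, and $g_i\le g_0$, for $i=1,2,3$.

The *price* of $e_i$ is $\lambda_i=g_0-g_i\ge0$, and we set $\lambda_0=0$. Put
$$\Phi=g_0-\beta(\lambda_1+\lambda_2+\lambda_3)=(1-3\beta)g_0+\beta(g_1+g_2+g_3).$$
Our aim is to reach $\Phi\ge\beta W$.

To start, give the three cut edges weight $0$. For each $i$, reduce $G_1$ at $e_i$, and let $D_i$ be the resulting set without $e_i$. Only two edges adjacent to $e_i$ lie in $E(X)$, so (1) gives $g_i\ge\beta(W-2m)$. Let $D_0$ be the heaviest of the three sets. Then $\Phi\ge\beta W-2\beta m$.

Suppose that, at some stage, $\Phi<\beta W$. In particular $m>0$. Give each $e_i$ the weight $\lambda_i$, keep $w$ on $E(X)$, and reduce $G_1$ at a heaviest edge. By (2), we obtain a deletable set $D^*$ whose weight in this weighting is at least
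$$\beta(W+\lambda_1+\lambda_2+\lambda_3)+(1-5\beta)m>g_0+(1-5\beta)m.$$
The set $D^*$ contains at most one cut edge. Let $j$ be its index, with $j=0$ if there is none. Then
$$w(D^*\cap E(X))>g_0-\lambda_j+(1-5\beta)m=g_j+(1-5\beta)m.$$
Replace $D_j$ by $D^*\cap E(X)$. If this set is heavier than $D_0$, replace $D_0$ by it as well. Since $1-3\beta>\beta$, the value of $\Phi$ grows by more than $\beta(1-5\beta)m$. After at most $\lceil2/(1-5\beta)\rceil$ such rounds, we therefore have $\Phi\ge\beta W$.

We now turn to the other side. Define a weighting $w_2$ of $G_2$ by $w_2(e_i)=\max\{0,w(e_i)-\lambda_i\}$ on the cut, and $w_2=w$ elsewhere. Call the algorithm on $G_2$, and let $D'$ be its output with all edges of $w_2$-weight $0$ discarded. Let $e_j$ be the cut edge in $D'$, again with $j=0$ if there is none. By Lemma 2.3, the set $D=D'\cup D_j$ is deletable in $G$. Moreover,
$$\begin{aligned}w(D)&=w_2(D')+\lambda_j+g_j=w_2(D')+g_0\\&\ge\beta\bigl(w(E(G))-W-\lambda_1-\lambda_2-\lambda_3\bigr)+g_0\\&=\beta\,w(E(G))+\Phi-\beta W\ \ge\ \beta\,w(E(G)).\end{aligned}$$

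It remains to bound the running time. Put $s=3+\lceil2/(1-5\beta)\rceil$, and fix an integer $p$ with $2^p\ge s+2$. We claim that there are at most $n^p$ calls in total. Case A makes one call, on $n-2$ vertices. Case B makes at most $s$ calls on $k=|X|-1\le n/2$ vertices, and one call on $n-k$ vertices. The claim follows by induction, since
$$n^p-(n-k)^p\ge(2^p-1)k^p\ge sk^p+1.$$

All 3-cuts can be listed by testing triples of edges. Finally, we may scale the weights to be integers. The total weight can increase only in a call on $k\le n/2$ vertices, and then by a factor of at most four. So all numbers have polynomial size. ∎

### 2.1 Other results about 2-edge-connected graphs

By Edmonds' perfect matching polytope theorem [4], the all-$\frac13$ vector of a bridgeless cubic graph is a convex combination of perfect matchings. Such a combination, with polynomially many terms, can be computed in polynomial time [5]. We use the following well-known consequence.

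**Lemma 2.4.** *Let $H$ be a 2-edge-connected graph of maximum degree at most three. One can compute in polynomial time a probability distribution on polynomially many even subgraphs $F$ of $H$ such that every edge lies in $F$ with probability $\frac23$. Every $F$ of positive probability contains exactly two edges of each 3-cut of $H$.*

*Proof.* If $H$ is a circuit, take $F=E(H)$ with probability $\frac23$, and $F=\emptyset$ otherwise. If not, suppress the vertices of degree two and choose a random perfect matching as above. Let $F$ be the subgraph of $H$ corresponding to its complement.

The number of edges of $F$ in a 3-cut is $0$ or $2$. Its expectation is $2$, so it is always $2$. ∎

Lempel, Even and Cederbaum [11] proved that, for every edge $st$ of a 2-connected graph, there is an *$st$-numbering*. This is an ordering of the vertices with $s$ first and $t$ last, in which every other vertex has both a lower and a higher neighbour.

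**Lemma 2.5.** *Let $r$ be a vertex of a 2-edge-connected graph $\Gamma$. There are two orderings of $V(\Gamma)$, both starting with $r$, such that:*

1. *in each ordering, every vertex other than $r$ has an edge to an earlier vertex; and*
2. *every vertex of degree three other than $r$ has two edges to earlier vertices in at least one of the orderings.*

*Proof.* For each block $B$, let $s_B$ be its vertex closest to $r$, and let $t_B$ be a neighbour of $s_B$ in $B$. Fix an $s_Bt_B$-numbering of $B$, which is trivial if $B$ has two vertices. List the blocks so that each $s_B$ is $r$ or belongs to an earlier block.

Both orderings start with $r$ and then go through the blocks in this order. The first lists the vertices of $B-s_B$ by increasing number, and the second lists them by decreasing number.

Let $v\ne r$, and let $B$ be the unique block with $v\in V(B)\setminus\{s_B\}$. In the first ordering, $v$ is preceded by its lower neighbours in $B$. In the second, it is preceded by its higher neighbours in $B$ and by $s_B$. Since $t_B$ is adjacent to $s_B$, this proves the first property.

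It also shows that each edge of $B$ at $v$ leads to an earlier vertex in at least one of the orderings. If $v$ has degree three, then all three of its edges lie in $B$, because $\Gamma$ has no bridge. The second property follows. ∎

## 3 Proof of Theorem 1.4

*Proof.* We begin with a standard reduction.

**Claim 1.** We may assume that $G$ is cubic.

*Proof of Claim 1.* The blocks of $G$ are 3-edge-connected, and tours of the blocks combine into a tour of $G$. So assume that $G$ has no cut-vertex.

Replace each vertex $v$ of degree $k\ge4$ by a circuit $C_v$ of length $k$ and weight $0$. Attach one of the old edges at $v$ to each vertex of $C_v$. A tour of the resulting cubic graph contracts to a tour of $G$ of the same weight.

Suppose that the new graph has a cut of size at most two. This cut splits some $C_v$, as otherwise it would be a cut of $G$. It therefore consists of two edges of $C_v$. Since $G-v$ is connected, all vertices outside $C_v$ lie on one side. But then the old edge at any vertex of $C_v$ on the other side also belongs to the cut, a contradiction. ■

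Write $V=V(G)$ and $E=E(G)$. For each real $t\ge0$, define the *light* and *heavy* edges by
$$L_t=\{e\in E:w(e)\le t\},\qquad S_t=E\setminus L_t.$$
Thus $w(A)=\int_0^\infty|A\cap S_t|\,dt$ for every $A\subseteq E$.

Let $\mathcal P_t$ consist of the vertex sets of the components of $(V,L_t)$ if this graph is disconnected, and let $\mathcal P_t=\emptyset$ otherwise. Every $X\in\mathcal P_t$ satisfies $\delta(X)\subseteq S_t$ and $d(X)\ge3$. Put
$$\mathcal Q_t=\{X\in\mathcal P_t:d(X)\ge4\}.$$
Finally, let $I_t$ be the set of heavy edges with both ends in the same component of $(V,L_t)$. Then
$$|S_t|=|I_t|+\frac12\sum_{X\in\mathcal P_t}d(X).\tag{3}$$

We now construct the tour. Define an auxiliary weighting by
$$\widehat w(e)=\int_0^\infty\bigl|\{X\in\mathcal Q_t:e\in\delta(X)\}\bigr|\,dt.$$
The integrand changes only at the edge weights and vanishes for large $t$, so $\widehat w$ can be computed in polynomial time.

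Fix a rational $\beta$ with $0<\beta<\frac15$. Apply Theorem 1.5 to $\widehat w$, and let $H=G-D$. Then $H$ is a 2-edge-connected spanning subgraph of $G$, and the inequality $\widehat w(E(H))\le(1-\beta)\widehat w(E)$ reads
$$\int_0^\infty\sum_{X\in\mathcal Q_t}d_H(X)\,dt\le(1-\beta)\int_0^\infty\sum_{X\in\mathcal Q_t}d(X)\,dt.\tag{4}$$

Let $F$ be the random even subgraph of $H$ given by Lemma 2.4. Starting from $(V,F)$, scan the edges of $G$ in order of non-decreasing weight, and add an edge whenever it joins two different components. Let $R$ be the set of edges added. The multiset $T$ consisting of $F$ and two copies of $R$ is a tour, and it uses every edge at most twice.

**Claim 2.** We have
$$w(T)=\int_0^\infty\Bigl(|F\cap S_t|+2\bigl(c(F\cup L_t)-1\bigr)\Bigr)\,dt.$$

*Proof of Claim 2.* Once the edges of $L_t$ have been scanned, the components are those of $(V,F\cup L_t)$. Exactly $c(F\cup L_t)-1$ further edges are added afterwards. This number is therefore $|R\cap S_t|$, and the formula follows from $w(T)=w(F)+2w(R)$. ■

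For $X\in\mathcal P_t$, put $\eta(X)=\frac13$ if $d_H(X)=3$, and $\eta(X)=\frac23$ otherwise.

**Claim 3.** For every $t\ge0$,
$$\mathbb E\Bigl[2\bigl(c(F\cup L_t)-1\bigr)\Bigr]\le\sum_{X\in\mathcal P_t}\eta(X).$$

*Proof of Claim 3.* If $\mathcal P_t=\emptyset$, both sides vanish. Otherwise, let $\Gamma$ arise from $H$ by identifying each $X\in\mathcal P_t$ to a single vertex and deleting the loops. The vertex $X$ has degree $d_H(X)$. Every cut of $\Gamma$ is a cut of $H$, so $\Gamma$ is 2-edge-connected. Moreover, $c(F\cup L_t)$ is the number of components of the spanning subgraph of $\Gamma$ with edge set $F\cap E(\Gamma)$.

Choose a vertex $r$ of $\Gamma$, and take the two orderings from Lemma 2.5. They do not depend on $F$. Call a vertex $X\ne r$ *exposed* in an ordering if none of its edges to earlier vertices lies in $F$. In either ordering, the first vertex of each component not containing $r$ is exposed. Hence $2(c(F\cup L_t)-1)$ is at most the number of exposed vertices, summed over the two orderings.

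In each ordering, a vertex $X\ne r$ has an edge to an earlier vertex. So it is exposed with probability at most $\frac13$.

If $d_H(X)=3$, then $X$ has two edges to earlier vertices in one of the orderings. By Lemma 2.4, at least one of these two edges lies in $F$, and so $X$ is never exposed in that ordering.

The expected contribution of $X$ is therefore at most $\eta(X)$. ■

**Claim 4.** We have
$$\mathbb E[w(T)]\le\int_0^\infty\Biggl(\frac23|I_t|+\frac43|\mathcal P_t\setminus\mathcal Q_t|+\sum_{X\in\mathcal Q_t}\frac{(1-\beta)d(X)+2}{3}\Biggr)dt.$$

*Proof of Claim 4.* Each edge of $H$ lies in $F$ with probability $\frac23$, and no other edge does. Thus
$$\mathbb E\,|F\cap S_t|\le\frac23|I_t|+\frac13\sum_{X\in\mathcal P_t}d_H(X).$$
By Claim 3, the expectation of the integrand in Claim 2 is at most
$$\frac23|I_t|+\sum_{X\in\mathcal P_t}\Bigl(\frac{d_H(X)}3+\eta(X)\Bigr).$$

If $X\notin\mathcal Q_t$, then $d_H(X)$ is $2$ or $3$. The term for $X$ is then $\frac23+\frac23$ or $1+\frac13$, which is $\frac43$ in both cases. If $X\in\mathcal Q_t$, the term is at most $(d_H(X)+2)/3$. We now integrate over $t$ and apply (4). ■

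To finish, take $\beta=\frac16$. For $X\in\mathcal P_t\setminus\mathcal Q_t$, we have $\frac43=\frac49d(X)$. For $X\in\mathcal Q_t$, the inequality $d(X)\ge4$ gives
$$\frac{(1-\beta)d(X)+2}{3}=\frac5{18}d(X)+\frac23\le\frac49d(X).$$
By Claim 4 and (3),
$$\mathbb E[w(T)]\le\frac89\int_0^\infty\Bigl(|I_t|+\frac12\sum_{X\in\mathcal P_t}d(X)\Bigr)dt=\frac89\int_0^\infty|S_t|\,dt=\frac89w(E).$$

There are only polynomially many choices of $F$. We compute $T$ for each of them and return the lightest. ∎

We close with two consequences. The first extends the result from the all-$\frac23$ vector to the nearby points of the subtour polytope. The four-thirds conjecture for arbitrary points, and in particular for half-integral ones, is not proved here.

**Corollary 3.1.** *Let $x$ be a point of the subtour polytope whose positive coordinates all exceed $\frac{13}{20}$. Then $\frac43x$ dominates a convex combination of tours of the support graph of $x$.*

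*Proof.* Let $G$ be the support graph, and let $\mu>\frac{13}{20}$ be the least positive coordinate.

If some edge has value $1$, then each of its ends is incident with exactly one further edge, also of value $1$. In this case $G$ is a Hamiltonian circuit, and we are done.

Otherwise, every cut of $G$ has at least three edges. Since $4\mu>2$, the graph $G$ is cubic. Choose a rational $\beta$ with $0<\beta<\frac15$ and $\beta\ge\frac32-2\mu$, and apply Claim 4 to any weighting $w$. Three inequalities bound its terms:

- for $e\in I_t$, we have $\frac23\le\frac43x_e$;
- for $X\in\mathcal P_t\setminus\mathcal Q_t$, we have $\frac43\le\frac23x(\delta(X))$;
- for $X\in\mathcal Q_t$, we have $(1-\beta)d(X)+2\le(\frac32-\beta)d(X)\le2\mu\,d(X)\le2x(\delta(X))$.

The integrand in Claim 4 is thus at most $\frac43x(S_t)$. Hence some tour has weight at most $\frac43\sum_ew(e)x_e$, and the result follows by separation, as in the introduction. ∎

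A weighting is *node-induced* if $w(uv)=y(u)+y(v)$ for some non-negative function $y$ on the vertices. The next statement improves the ratio $\frac75$ of Haddadan, Newman and Ravi [8].

**Corollary 3.2.** *There is a polynomial-time $\frac43$-approximation algorithm for finding a lightest tour in a 3-edge-connected cubic graph with a node-induced weighting.*

*Proof.* A tour has degree at least two at every vertex, so its weight is at least $2\sum_vy(v)=\frac23w(E(G))$. Now apply Theorem 1.4. ∎
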